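\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Critical dimensions for the extremal solutions of two elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the extremal solutions of the Dirichlet problems
\[ (G)_{\lambda,\gamma}\quad -\Delta u=\lambda f'(u)g(v),\quad -\Delta v=\gamma f(u)g'(v)\quad\text{in }\Omega,\]
\[ (H)_{\lambda,\gamma}\quad -\Delta u=\lambda f(u)g'(v),\quad -\Delta v=\gamma f'(u)g(v)\quad\text{in }\Omega,\]
for general increasing, convex and superlinear $f$ and $g$. For $(G)_{\lambda,\gamma}$ we prove that they are bounded in every smooth bounded domain of $\R^N$ with $N\le 9$, which is optimal. This follows from a global H\"older estimate for stable solutions of gradient systems which, already for a single equation, dispenses with the convexity assumption in the boundary theorem of Cabr\'e, Figalli, Ros-Oton and Serra. For $(H)_{\lambda,\gamma}$ the analogous statement is false. The extremal solutions are bounded in convex domains if $N\le3$ and in balls if $N\le4$, but they can be singular in a ball for every $N\ge5$.
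\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the systems
\[
(G)_{\lambda,\gamma}\ \left\{\begin{array}{ll}
-\Delta u=\lambda f'(u)g(v)&\text{in }\Omega,\\
-\Delta v=\gamma f(u)g'(v)&\text{in }\Omega,\\
u=v=0&\text{on }\partial\Omega,
\end{array}\right.
\qquad
(H)_{\lambda,\gamma}\ \left\{\begin{array}{ll}
-\Delta u=\lambda f(u)g'(v)&\text{in }\Omega,\\
-\Delta v=\gamma f'(u)g(v)&\text{in }\Omega,\\
u=v=0&\text{on }\partial\Omega,
\end{array}\right.
\]
studied by Cowan and Fazly \cite{CF}. Here $\lambda,\gamma>0$ and $\Omega\subset\R^N$, $N\ge2$, is a smooth bounded domain. Both nonlinearities are subject to the condition
\[ (R)\qquad f\in C^\infty[0,\infty)\text{ is convex},\quad f(0)=1,\quad f'(0)>0,\quad \lim_{s\to\infty}f(s)/s=\infty .\]

The model is the Dirichlet problem for $-\Delta u=\lambda f(u)$. Its minimal solutions increase, as $\lambda$ tends to a critical value, to the extremal solution $u^*$; see \cite{BV}. The following is known.
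\begin{itemize}
\item (\cite{Ned,C10,Vil,CC}) $u^*$ is bounded if $N\le4$, and in a ball if $N\le9$.
\item (\cite{CFRS}) $u^*$ is bounded in every smooth domain if $N\le9$. This fails for $N\ge10$ \cite{JL}.
\item (\cite{HZZ}) The interior estimate for stable solutions in dimensions $N\le9$ needs no sign condition on $f$.
\end{itemize}
The boundary estimates of \cite{CFRS,C22,Ern} require $f\ge0$, $f'\ge0$ and $f''\ge0$, and Cabr\'e \cite[\S3.5.5]{C26} asks whether these conditions can be relaxed. (Work on the scalar boundary problem is announced in \cite{HZZ}.) Convexity is a real obstacle for systems, since $f'(u)g(v)$ need not be a convex function of $(u,v)$.

For the systems we use the framework of Montenegro \cite{Mont}. Let $\cU$ be the set of $(\lambda,\gamma)\in(0,\infty)^2$ for which there is a nonnegative classical solution, and let $\Upsilon=\partial\cU\cap(0,\infty)^2$. Fix $(\lambda^*,\gamma^*)\in\Upsilon$ and write either system, with parameters $(t\lambda^*,t\gamma^*)$, as
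\[ -\Delta w=t\,h(w),\qquad w=(u,v).\]
The components of $h$ are positive and nondecreasing in each variable. Monotone iteration gives a minimal solution $w_t=(u_t,v_t)$ for each $0<t<1$, and $w_t$ increases with $t$. The \emph{extremal solution} is $(u^*,v^*)=\lim_{t\uparrow1}w_t$.

The main result of \cite{CF} says that the extremal solutions of $(G)_{\lambda,\gamma}$ are bounded if $\Omega$ is convex, $N\le3$, $f'$ and $g'$ are convex, and $f'',g''\to\infty$. In a ball, $N\le9$ is reached there. Fazly \cite{Faz} extended the radial result to symmetric systems of $m$ equations. Costa, de Souza and Montenegro \cite{CSM} treated general potentials, again in balls for $N\le9$ and in convex domains for $N\le3$. We know of no result for general $f,g$ in a nonradial domain with $N\ge4$. For $(H)_{\lambda,\gamma}$, boundedness is proved in \cite{CF} in convex domains of $\R^3$ when $f''\ge c>0$ and $g(v)=(1+v)^q$. The case of general $f$ and $g$ is left open there, even in a ball.

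We settle the question for $(G)_{\lambda,\gamma}$: under $(R)$ alone, and in every smooth domain, the extremal solutions are bounded for $N\le9$. For $(H)_{\lambda,\gamma}$ we show that in a ball they are bounded for all $f$ and $g$ if and only if $N\le4$. We also prove boundedness in convex domains for $N\le3$. We do not decide the remaining cases for $(H)_{\lambda,\gamma}$, namely nonconvex domains with $N\le4$, and convex domains other than balls with $N=4$.

All that we need about minimal solutions is in the next lemma, a variant of results in \cite{Mont} and \cite[Lemma 1.1]{CF}. Inequalities between vectors are meant componentwise, and $M_t=t\,Dh(w_t)$. This matrix has nonnegative entries.

\begin{lemma}\label{basic}
\begin{enumerate}
\item $\sup_{t<1}\|w_t\|_{L^1(\Omega)}<\infty$.
\item For almost every $t\in(0,1)$ there is $\zeta\in C^2(\overline\Omega;\R^2)$ with $\zeta>0$ and $-\Delta\zeta>M_t\zeta$ in $\Omega$, and $\zeta=0$ on $\partial\Omega$.
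\item Let $M(x)$ be a bounded symmetric $m\times m$ matrix with nonnegative entries. If $-\Delta\zeta\ge M\zeta$ for some $\zeta>0$ of class $C^2$, then $\int M\xi\cdot\xi\le\int|\nabla\xi|^2$ for all $\xi\in H_0^1(\Omega;\R^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(\mu_1,\phi_1)$ be the first Dirichlet eigenpair. For both systems $h_1+h_2\ge c(f(u)+g(v))$. Hence $t(h_1+h_2)\ge2\mu_1(u+v)-C$ for $t\ge1/2$. Testing with $\phi_1$ bounds $\int(u_t+v_t)\phi_1$, and so also $\int(h_1+h_2)(w_t)\phi_1$. Now test with the torsion function, which is at most $C\phi_1$.

(2) Take a point $t$ where the monotone function $t\mapsto\int(u_t+v_t)$ is differentiable. As $s\downarrow0$, the quotients $\zeta_s=(w_t-w_{t-s})/s\ge0$ are bounded in $L^1$. They solve $-\Delta\zeta_s=M^s\zeta_s+h(w_t)$, where
\[ M^s=(t-s)\int_0^1Dh\big(w_{t-s}+\tau(w_t-w_{t-s})\big)\,d\tau \]
is bounded uniformly in $s$. By bootstrap, $\zeta_s$ is bounded in every $W^{2,p}$. So $M^s\to M_t$ uniformly, and a subsequence of $\zeta_s$ converges to a solution $\zeta\ge0$ of $-\Delta\zeta=M_t\zeta+h(w_t)$. It is positive by the maximum principle.

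(3) For $\xi\in C_c^\infty$, testing with $(\xi^i)^2/\zeta^i$ gives $\int|\nabla\xi^i|^2\ge\sum_j\int M_{ij}(\xi^i)^2\zeta^j/\zeta^i$. Sum over $i$ and use $(\xi^i)^2\zeta^j/\zeta^i+(\xi^j)^2\zeta^i/\zeta^j\ge2\xi^i\xi^j$.
\end{proof}

Section 2 contains the regularity theorems. In Section 3 we exhibit nonlinearities which show that the dimensions $9$ and $4$ are optimal.

\section{General nonlinearities}

Our main result is the following.

\begin{thm}\label{G}
Let $\Omega\subset\R^N$ be a smooth bounded domain, let $f$ and $g$ satisfy $(R)$, and let $(\lambda^*,\gamma^*)\in\Upsilon$. The extremal solution of $(G)_{\lambda^*,\gamma^*}$ satisfies $u^*,v^*\in H_0^1(\Omega)$, and:
\begin{enumerate}
\item if $N\le9$, it is bounded, and hence a classical solution;
\item if $N\ge10$ and $\tau<2+2\sqrt{N-1}$, then $\int_{\Omega\cap B_r(x)}(|\nabla u^*|^2+|\nabla v^*|^2)\le C_\tau r^\tau$ for all $x\in\overline\Omega$ and $r\le1$.
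\end{enumerate}
\end{thm}

It comes from an estimate that does not depend on the nonlinearity. Let $F\in C^2([0,\infty)^m)$ satisfy
\begin{equation}\label{F}
\partial_iF\ge0,\qquad \partial_{ij}F\ge0\qquad(1\le i,j\le m).
\end{equation}
A solution $w=(w^1,\dots,w^m)$ of $-\Delta w=\nabla F(w)$ is \emph{stable} if, with $M=D^2F(w)$,
\[ Q(\xi):=\int|\nabla\xi|^2-M\xi\cdot\xi\ \ge0\qquad\text{for all }\xi\in H^1_0 .\]

\begin{thm}\label{apriori}
Let $\Omega\subset\R^N$ be a smooth bounded domain and assume \eqref{F}. Let $w\in C^2(\overline\Omega;[0,\infty)^m)$ be a stable solution of $-\Delta w=\nabla F(w)$ in $\Omega$ with $w=0$ on $\partial\Omega$. Then:
\begin{enumerate}
\item $\|\nabla w\|_{L^{2N/(N-1)}(\Omega)}\le C\|w\|_{L^1(\Omega)}$;
\item if $N\le9$, then $\|w\|_{C^{\alpha}(\overline\Omega)}\le C\|w\|_{L^1(\Omega)}$, where $\alpha=\alpha(N,m)>0$;
\item if $N\ge10$ and $\tau<2+2\sqrt{N-1}$, then $\int_{\Omega\cap B_r(x)}|\nabla w|^2\le Cr^\tau\|w\|_{L^1(\Omega)}^2$ for $x\in\overline\Omega$ and $r\le1$.
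\end{enumerate}
The constants $C$ depend only on $\Omega$, $m$ and, in (3), on $\tau$.
\end{thm}

For $m=1$, condition \eqref{F} only says that the nonlinearity is nonnegative and nondecreasing. Thus the convexity assumption in \cite[Theorem 1.5]{CFRS} is not needed.

For the second system we have the following.

\begin{thm}\label{H}
Let $f$ and $g$ satisfy $(R)$ and let $(\lambda^*,\gamma^*)\in\Upsilon$. Suppose that $\Omega$ is convex and $N\le3$, or that $\Omega$ is a ball and $N=4$. Then the extremal solution of $(H)_{\lambda^*,\gamma^*}$ is bounded.
\end{thm}

\begin{remark}
The condition $f'(0)>0$, also assumed in \cite[Theorem 2.1]{CF}, cannot be omitted. For $f=1+u^2$ and $g=1+v+v^2$, the minimal solution of $(G)_{\lambda,\gamma}$ is $(0,v)$ with $-\Delta v=\gamma(1+2v)$. It tends to infinity everywhere as $\gamma\uparrow\mu_1/2$.
\end{remark}

The proof of Theorem \ref{apriori} rests on three lemmas. The first two adapt to systems the test functions of \cite{CFRS}. They also use the geometric inequality of Sternberg and Zumbrun \cite{SZ} (see \cite{FG} for systems), a truncated weight in the spirit of \cite{PZZ}, and the observation in \cite{Peng} that the Sobolev inequality gives the exponent $2N/(N-1)$. The new point is the boundary case of Lemma \ref{decay}, which is where \cite{CFRS,C22} use convexity. We use two Pohozaev identities instead. The argument was suggested by the boundary theory of harmonic maps \cite{SU}.

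We work in the following setting. Either $D=\R^N$ (the \emph{interior case}), or $D=\{x_N>\varphi(x')\}$ (the \emph{boundary case}), where $\varphi$ is smooth and
\[ \varphi(0)=0,\qquad\nabla\varphi(0)=0,\qquad |D^2\varphi|+|D^3\varphi|\le\theta\le1\quad\text{for }|x'|<4 .\]
In the interior case we put $\theta=0$. Let $D_r=D\cap B_r$ and $\Gamma=\partial D\cap B_4$, and let $\nu$ be the outer normal.

A \emph{local solution} is a nonnegative stable solution $w$ in $D_4$, for some $F$ satisfying \eqref{F}, which vanishes on $\Gamma$ and lies in $W^{3,p}(D_4)$ for all $p<\infty$. The solutions in Theorem \ref{apriori} have this regularity. If $c>0$ and $R\le1$, then $cw(R\,\cdot)$ is again a local solution, with $R\theta$ in place of $\theta$. We write
\[ E=\int_{D_4}|\nabla w|^2,\qquad P=F(w)-F(0),\qquad L=-\Delta-M,\]
and we extend $w$ and $P$ by zero outside $D$. Constants in the three lemmas depend only on $N$ and $m$.

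We use two identities, both obtained by integrating by parts. If $z\in W^{2,p}(D_4;\R^m)$ for all $p<\infty$, and $\eta$ is Lipschitz with compact support in $B_4$, then
\begin{equation}\label{Qz}
Q(z\eta)=\int_D\big(z\cdot Lz\,\eta^2+|z|^2|\nabla\eta|^2\big)+\frac12\int_\Gamma\eta^2\,\partial_\nu|z|^2 .
\end{equation}
The Pohozaev identity states that for $X\in C_c^1(B_4;\R^N)$,
\begin{equation}\label{poh}
\int_D\Big(\frac12|\nabla w|^2-P\Big)\dv X-\sum_i\int_D\nabla w^i\cdot DX\,\nabla w^i=-\frac12\int_\Gamma|\nabla w|^2\,X\cdot\nu .
\end{equation}

\begin{lemma}\label{hess}
Every local solution satisfies
\begin{equation}\label{hess1}
\sum_i\int_{D_2}|\nabla w^i|\,|D^2w^i|\le CE .
\end{equation}
In the boundary case we also have $P\ge0$ and
\begin{equation}\label{hess2}
\int_{D_3}P+\int_{\Gamma\cap B_{5/2}}|\nabla w|^2\le CE .
\end{equation}
Consequently $|\nabla w^i|\nabla w^i$ has norm at most $CE$ in $BV(B_2)$, and the gradients of the local solutions with $E\le1$ form a precompact subset of $L^2(B_2)$.
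\end{lemma}

\begin{proof}
Step 1. Consider the boundary case. By \eqref{F},
\[ 0\le P=\int_0^1w\cdot\nabla F(sw)\,ds\le w\cdot\nabla F(w)=-w\cdot\Delta w .\]
Multiply by a cut-off function, integrate by parts and use the Poincar\'e inequality. This gives $\int_{D_3}P\le CE$. Next take $X=\phi e_N$ in \eqref{poh}, where $0\le\phi\in C_c^\infty(B_3)$ equals $1$ on $B_{5/2}$. Since $-e_N\cdot\nu\ge c>0$, we obtain \eqref{hess2}.

Step 2. Let $a^i=|\nabla w^i|$ and $\cA_i^2=|D^2w^i|^2-|\nabla a^i|^2$. Fix $\psi\in C_c^\infty(B_{5/2})$ with $0\le\psi\le1$ and $\psi=1$ on $B_2$, and put
\[ I=\sum_i\int_Da^i|D^2w^i|\psi^3,\qquad J=\sum_i\int_D\cA_i^2\psi^4 .\]
Where $a^i>0$, take an orthonormal frame containing $e=\nabla w^i/a^i$. Every entry of $D^2w^i$ other than $w^i_{ee}$ is bounded by $\cA_i$. As $\Delta w^i\le0$, it follows that
\[ |D^2w^i|\le-\Delta w^i+C\cA_i,\qquad \dv(a^i\nabla w^i)=a^i(\Delta w^i+w^i_{ee})\le2a^i\Delta w^i+Ca^i\cA_i .\]
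So $a^i|D^2w^i|\le-\frac12\dv(a^i\nabla w^i)+Ca^i\cA_i$, and this holds trivially where $a^i=0$. We integrate against $\psi^3$ and bound the term on $\Gamma$ by \eqref{hess2}. This gives
\begin{equation}\label{IJ}
I\le CE+C\sqrt{EJ}.
\end{equation}

Step 3. We claim that $J\le C(E+I)$. Let $\eta=\psi^2$ and $a=(a^1,\dots,a^m)$. Since $M_{ij}\ge0$, we have $M_{ij}a^ia^j\ge M_{ij}\nabla w^i\cdot\nabla w^j$. Using $L\partial_kw=0$ and \eqref{Qz}, we get
\begin{equation}\label{Qa}
Q(a\eta)\le\sum_kQ(\eta\,\partial_kw)-J\le CE+\frac12\int_\Gamma\eta^2\partial_\nu|\nabla w|^2-J .
\end{equation}
In the interior case $Q(a\eta)\ge0$, and the claim follows.

In the boundary case let $n=(-\nabla\varphi,1)/\sqrt{1+|\nabla\varphi|^2}$ and $b^i=n\cdot\nabla w^i$. Since $w\ge0$ vanishes on $\Gamma$, we have $a=b$ there. Moreover $|\nabla w|^2-|b|^2=\sum_i|\nabla w^i-b^in|^2$ has zero gradient on $\Gamma$. From $L\partial_kw=0$ we get
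\[ |(Lb)^i|+|\nabla b^i|\le C(|D^2w^i|+a^i).\]
Therefore \eqref{Qa}, together with \eqref{Qz} for $z=b$, yields $Q(a\eta)-Q(b\eta)\le C(E+I)-J$. Since $\eta^2+\eta|\nabla\eta|\le C\psi^3$, the bilinear form of $Q$ satisfies
\[ |Q(b\eta,(a-b)\eta)|=\Big|\int_DL(b\eta)\cdot(a-b)\eta\Big|\le C(E+I).\]
As $(a-b)\eta$ vanishes on $\Gamma$, stability gives
\[ 0\le Q((a-b)\eta)=Q(a\eta)-Q(b\eta)-2Q(b\eta,(a-b)\eta)\le C(E+I)-J .\]
This proves the claim. With \eqref{IJ} it gives $J\le CE$ and $I\le CE$, hence \eqref{hess1}.

The $BV$ bound follows from \eqref{hess1}, with the jump across $\Gamma$ controlled by \eqref{hess2}. The last assertion follows from the compactness of $BV(B_2)\subset L^1(B_2)$ and the inequality $|y-z|^2\le2\big||y|y-|z|z\big|$ in $\R^N$.
\end{proof}

For $N\ge3$ we set
\[ \sigma=\min\{N-2,\,2+2\sqrt{N-1}\},\qquad \cE(r)=r^{-\sigma}\int_{B_r}|\nabla w|^2,\qquad c_N=N-2+\sigma-\frac{\sigma^2}4 .\]
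If $N\le9$, then $\sigma=N-2$ and $c_N=(N-2)(10-N)/4>0$. If $N\ge10$, then $\sigma=2+2\sqrt{N-1}$ and $c_N=0$.

\begin{lemma}\label{radial}
Let $N\ge3$, $0<\rho\le1$ and $\theta\le\rho^N$. Every local solution satisfies
\[ \cE(\rho)+c_N\int_{B_1\setminus B_\rho}|x|^{-\sigma}|\partial_rw|^2\le C\cE(4).\]
\end{lemma}

\begin{proof}
Let $X=x$ in the interior case and $X=x+(x'\cdot\nabla\varphi-\varphi)e_N$ in the boundary case. Then $X$ is tangent to $\Gamma$ and $\|X-x\|_{C^2(B_4)}\le C\theta$. So $z^i=X\cdot\nabla w^i$ vanishes on $\Gamma$, and
\[ -(Lz)^i=2\Delta w^i+O(\theta)\big(|D^2w^i|+|\nabla w^i|\big).\]
Let $\eta=\max\{|x|,\rho\}^{-\sigma/2}\psi$, where $\psi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Then $\theta(\eta^2+|\nabla\eta|^2)\le C\theta\rho^{-N}\le C$. Stability, \eqref{Qz} and \eqref{hess1} give
\[ 2\int_Dz\cdot\Delta w\,\eta^2\le\int_D|z|^2|\nabla\eta|^2+CE .\]
On the left we use
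\[ 2z^i\Delta w^i=\dv\big(2z^i\nabla w^i-|\nabla w^i|^2X\big)+|\nabla w^i|^2\dv X-2\nabla w^i\cdot DX\,\nabla w^i \]
and integrate by parts. There are no terms on $\Gamma$. Replacing $X$ by $x$ then costs at most $CE$, so
\[ \sum_i\int_D|\nabla w^i|^2\big((N-2)\eta^2+x\cdot\nabla\eta^2\big)-2(x\cdot\nabla w^i)\,\nabla w^i\cdot\nabla\eta^2-(x\cdot\nabla w^i)^2|\nabla\eta|^2\le CE .\]
In $B_\rho$ the integrand, summed over $i$, is $(N-2)\rho^{-\sigma}|\nabla w|^2$. In $B_1\setminus B_\rho$ it is
\[ |x|^{-\sigma}\Big((N-2-\sigma)|\nabla w|^2+\big(2\sigma-\tfrac{\sigma^2}4\big)|\partial_rw|^2\Big)\ge c_N|x|^{-\sigma}|\partial_rw|^2 .\]
In $B_2\setminus B_1$ it is at least $-C|\nabla w|^2$. The lemma follows.
\end{proof}

\begin{lemma}\label{decay}
Let $3\le N\le9$. There are $\rho,\theta_0\in(0,1)$ such that every local solution with $\theta\le\theta_0$ satisfies $\cE(\rho)\le\frac12\cE(4)$.
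\end{lemma}

\begin{proof}
Step 1. Suppose not, and let $\rho_k=k^{-2k}$. There are local solutions with $\theta_k\le\rho_k^N$, $\cE_k(4)=1$ and $\cE_k(\rho_k)>\frac12$. We may assume that all of them are in the interior case, or all in the boundary case.

Lemma \ref{radial} gives $\cE_k(r)\le C$ for $\rho_k\le r\le4$. Applied after a dilation by $R\in[\rho_k,1]$, it also gives $\cE_k(\rho_k)\le C\cE_k(4R)$. Thus
\[ c\le\cE_k(r)\le C\qquad\text{for }4\rho_k\le r\le4 .\]
Divide $B_1\setminus B_{\rho_k}$ into $k$ annuli whose radii have ratio $k^2$. By Lemma \ref{radial}, on one of them, say $\{r_k/k<|x|<kr_k\}$, the integral of $|x|^{2-N}$ times the squared radial derivative is at most $C/k$.

Let $w_k$ be the $k$th solution composed with $x\mapsto r_kx$, and let $P_k$ and $\Gamma_k$ be the corresponding potential and boundary. For each $R>0$ and all large $k$,
\[ cR^{N-2}\le\int_{B_R}|\nabla w_k|^2\le CR^{N-2}.\]
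By Lemma \ref{hess}, applied at every scale, a subsequence of $\nabla w_k$ converges in $L^2_{\rm loc}(\R^N)$ to $\nabla W$, where $W\in H^1_{\rm loc}(\R^N;\R^m)$. We have $\nabla W\not\equiv0$ and $\partial_rW=0$. So $W$ is homogeneous of degree $0$, and $|\nabla W|^2$ is homogeneous of degree $-2$. Below, $\phi=\phi(|x|)$ is any smooth nonincreasing function with compact support which equals $1$ near the origin.

Step 2: the interior case. Each $-\Delta W^i$ is a nonnegative measure, and $\int\nabla W^i\cdot\nabla\phi=0$ for every $\phi$. So $W$ is harmonic in $\R^N$. Being homogeneous of degree $0$, it is constant, a contradiction.

Step 3: the boundary case. Now $\nabla W=0$ in $\{x_N<0\}$. By \eqref{hess2}, for each $R$ and all large $k$,
\[ \int_{B_R}P_k\le CR^{N-2},\qquad\int_{\Gamma_k\cap B_R}|\nabla w_k|^2\le CR^{N-3}.\]
Along a subsequence, $P_k\,dx$ converges weakly to a measure $\pi\ge0$ with $\pi(B_R)\le CR^{N-2}$.

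Take $X=\phi x$ in \eqref{poh}. The right side tends to zero, because $x\cdot\nu\to0$ locally uniformly on $\Gamma_k$. Since $\partial_rW=0$, we obtain
\[ \int\dv(\phi x)\,d\pi=\frac12\int|\nabla W|^2\big((N-2)\phi+r\phi'\big).\]
By homogeneity, the right side is a multiple of $\int_0^\infty(r^{N-2}\phi)'\,dr=0$. Applying this to $\phi(\cdot/R)$, we see that $R^{-N}\int\phi(|x|/R)\,d\pi$ has zero derivative in $R$. This quantity is $O(R^{-2})$ as $R\to\infty$, so it vanishes. Hence $\pi=0$.

Finally take $X=\phi e_N$ in \eqref{poh}. The right side is nonnegative. Passing to the limit with $\pi=0$ and $\partial_rW=0$, we find
\[ \int_{\{x_N>0\}}|\nabla W|^2\,\phi'(|x|)\,\frac{x_N}{|x|}\ge0 .\]
Since $\phi'\le0$ and $\phi'\not\equiv0$, homogeneity forces $\nabla W\equiv0$. This is again a contradiction.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{apriori}.}
Extend $w$ by zero. Let $B_R(x)$ be contained in $\Omega$, or let $x\in\partial\Omega$ and $R$ be small. After a rigid motion and a dilation, the restriction of $w$ to this ball is a local solution with $\theta\le C_\Omega R$.

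(1) Cover $\overline\Omega$ by the halves of finitely many such balls. Lemma \ref{hess} and the embedding $BV\subset L^{N/(N-1)}$ give $\|\nabla w\|_{L^{2N/(N-1)}}\le C\|\nabla w\|_{L^2}$. The lemma also shows that the gradients of all solutions with $\|\nabla w\|_{L^2}=1$, as $F$ varies, are precompact in $L^2(\Omega)$. So no sequence of such solutions tends to zero in $L^1$. Since the class of solutions is invariant under $w\mapsto cw$, this means that $\|\nabla w\|_{L^2}\le C\|w\|_{L^1}$. This proves (1), and also (2) when $N=2$.

(2) and (3). If $3\le N\le9$, let $\rho,\theta_0$ be as in Lemma \ref{decay}. Define $\alpha$ by $(\rho/4)^{2\alpha}=\frac12$ and put $\tau=N-2+2\alpha$. If $N\ge10$ and $0<\tau<\sigma$, choose $\rho$ so small that the constant of Lemma \ref{radial} is at most $(\rho/4)^{\tau-\sigma}$, and put $\theta_0=\rho^N$. In both cases, local solutions with $\theta\le\theta_0$ satisfy
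\[ \int_{B_\rho}|\nabla w|^2\le(\rho/4)^\tau\int_{B_4}|\nabla w|^2 .\]
Dilation does not increase $\theta$, so we may iterate. There is thus $R_0>0$ such that
\[ \int_{B_r(x)}|\nabla w|^2\le C\Big(\frac rR\Big)^\tau\int_{B_R(x)}|\nabla w|^2\qquad(r\le R\le R_0)\]
whenever $x\in\partial\Omega$ or $B_R(x)\subset\Omega$.

Now let $x\in\Omega$ have distance $d$ from $\partial\Omega$, and let $\bar x$ be a nearest boundary point. For $r\ge d$ we use $B_r(x)\subset B_{2r}(\bar x)$. For $r<d$ we first use the interior estimate up to the radius $\min\{d,R_0\}$, and then $B_d(x)\subset B_{2d}(\bar x)$. With (1), this gives $\int_{B_r(x)}|\nabla w|^2\le Cr^\tau\|w\|_{L^1}^2$. This is (3), and (2) follows from Morrey's lemma.
\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{G}.}
Take $t\ge1/2$ as in Lemma \ref{basic}(2), and let $\lambda=t\lambda^*$, $\gamma=t\gamma^*$. The pair $(u_t/\sqrt\lambda,v_t/\sqrt\gamma)$ solves $-\Delta w=\nabla F(w)$ with
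\[ F(w)=f(\sqrt\lambda\,w^1)\,g(\sqrt\gamma\,w^2),\]
and $(R)$ implies \eqref{F}. It is stable, by Lemma \ref{basic}(3) applied to $(\zeta^1/\sqrt\lambda,\zeta^2/\sqrt\gamma)$. By Lemma \ref{basic}(1), the estimates of Theorem \ref{apriori} are uniform in $t$. Let $t\uparrow1$.
\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{H}.}
We consider values of $t$ close to $1$ as in Lemma \ref{basic}(2), and write $w=w_t$, $M=M_t$ and $A=-\Delta w=th(w)$. Constants do not depend on $t$. Let $\delta$ be the distance to $\partial\Omega$.

Step 1. We use a standard consequence of the moving plane method for cooperative systems (\cite{Troy}; see \cite[Remark 2.1]{CF}). In a smooth bounded convex domain, positive solutions with zero boundary values are bounded by $C_\Omega\|w\|_{L^1}$ in a neighbourhood of $\partial\Omega$ that depends only on $\Omega$. By Lemma \ref{basic}(1) and elliptic estimates, $w$ is therefore bounded in $C^2(\{\delta\le\eps\})$ for some $\eps>0$. In particular $\int_\Omega A^i=\int_{\partial\Omega}|\nabla w^i|\le C$.

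Step 2. Suppose that $f''=0$ on $[0,\sup u^*)$. Then $u^*$ is bounded, because $f$ is superlinear. Also $v_t$ solves the single equation $-\Delta v=t\gamma^*f'(0)g(v)$. It is stable by Lemma \ref{basic}(3), since $-\Delta\zeta^2\ge M_{22}\zeta^2$. So $v^*$ is bounded, by Theorem \ref{apriori} with $m=1$. The same argument applies if $g''=0$ on $[0,\sup v^*)$.

We may therefore assume that $f''\ge c>0$ on an interval $(s_1,s_2)$, where $0<s_1<s_2<\max u_{t_0}$ for some $t_0<1$, and likewise for $g$. Let $\Theta$ be the continuous function equal to $0$ below $s_1$, equal to $1$ above $s_2$, and affine in between. Then
\[ \int|\nabla\Theta(u_t)|^2=\frac1{s_2-s_1}\int\Theta(u_t)A^1\le C .\]
For $t\ge t_0$, the Poincar\'e and Cauchy--Schwarz inequalities give
\[ 0<\int\Theta(u_{t_0})\le\int\Theta(u_t)\le C\int|\nabla\Theta(u_t)|\le C\,|\{s_1<u_t<s_2\}|^{1/2}.\]
Since $u_t\le C\delta$ near $\partial\Omega$, after decreasing $\eps$ the last set lies in $K=\{\delta\ge\eps\}$. The same holds for $v_t$. As $M_{21}=t\gamma^*f''(u)g(v)$ and $M_{12}=t\lambda^*f(u)g''(v)$, we conclude that
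\begin{equation}\label{coupled}
\int_KM_{12}\ge c,\qquad\int_KM_{21}\ge c .
\end{equation}

Step 3. The Green function $G$ of $\Omega$ is bounded below on $K\times K$. So $\min_K\zeta^i\ge c\int_K(M\zeta)^i$ for $i=1,2$. By \eqref{coupled}, the two minima are comparable. After multiplying $\zeta$ by a constant, we thus have
\[ \zeta^i\ge1\ \text{ on }K,\qquad\int_K(M\zeta)^i\le C\qquad(i=1,2).\]
Let $\xi\ge0$ be continuous on $K$, with $\xi^i\le C_0$ on $\partial K$. Suppose that $\xi^i$ is $C^2$ and satisfies $-\Delta\xi^i\le(M\xi)^i$ on the part of the interior of $K$ where it is positive. We claim that $\xi\le C_0\zeta$. Otherwise $k=\max_i\max_K\xi^i/\zeta^i>C_0$ is attained at an interior point for some $i$. At that point
\[ 0\le-\Delta(\xi^i-k\zeta^i)<\big(M(\xi-k\zeta)\big)^i\le0,\]
which is impossible. Consequently
\begin{equation}\label{Mxi}
\int_K(M\xi)^i\le CC_0 .
\end{equation}

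Step 4. Let $N\le3$ and $\xi^i=|\nabla w^i|$. Where $\xi^i>0$, we have $-\Delta\xi^i\le|\nabla A^i|$, and everywhere $|\nabla A^i|\le(M\xi)^i$. By \eqref{Mxi} and Step 1, $\int_\Omega|\nabla A^i|\le C$. Now $A^i-th_i(0)$ vanishes on $\partial\Omega$, and $G(x,y)\le C|x-y|^{-1}$. Hardy's inequality in $L^1$ gives
\[ w^i(x)\le C+C\int_\Omega\frac{|A^i(y)-th_i(0)|}{|x-y|}\,dy\le C+C\int_\Omega|\nabla A^i|\le C .\]

Step 5. Let $N=4$ and, after a dilation, $\Omega=B_1$. The minimal solution is radial and decreasing, so $A$ is radial and nonincreasing. Put $\xi=-w_r/r$. This smooth function is $1/N$ times the mean of $A$ over $B_r$, so $\xi_r\le0$. Differentiating the system gives
\[ -\Delta\xi=M\xi+\frac2r\,\xi_r\le M\xi,\qquad M\xi=-\frac{A_r}r .\]
By \eqref{Mxi} and Step 1, $\int_0^1|A^i_r|r^2\,dr\le C$. Hence
\[ \max w^i=w^i(0)=\frac12\int_0^1A^i\,(r-r^3)\,dr\le\frac14A^i(1)+\frac14\int_0^1|A_r^i|\,r^2\,dr\le C .\]
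\hfill$\Box$

\section{Particular nonlinearities}

We now turn to optimality, in $\Omega=B_1$. For $(G)_{\lambda,\gamma}$ the scalar examples of \cite{JL,BV} suffice. If $f=g$ and $\lambda=\gamma$, the minimal solution has $u=v$ and solves $-\Delta u=\lambda f(u)f'(u)$. For $f=e^u$ and $N\ge10$, this gives $u^*=-\log|x|$. For $N\ge11$ and $f=(1+u)^p$, with $2p-1$ the Joseph--Lundgren exponent, it gives $u^*=|x|^{-N/2+\sqrt{N-1}+2}-1$. So neither the dimension $9$ nor the number $2+2\sqrt{N-1}$ in Theorem \ref{G} can be increased.

For $(H)_{\lambda,\gamma}$ singularities appear much earlier.

\begin{thm}\label{counter}
Let $N\ge5$ and $\Omega=B_1$. There are $f$ and $g$ satisfying $(R)$, with $f'',g''>0$ and $f''(s),g''(s)\to\infty$ as $s\to\infty$, such that $(1,1)\in\Upsilon$ and both components of the extremal solution of $(H)_{1,1}$ are unbounded.
\end{thm}

\begin{remark}
These $f$ and $g$ satisfy the hypotheses of the radial theorem for $(G)_{\lambda,\gamma}$ in \cite[Theorem 2.2]{CF}. The analogue of that theorem for $(H)_{\lambda,\gamma}$, left open there, is therefore false for $5\le N\le9$. In the construction, $f'(u)$ and $g'(v)$ take turns in growing almost like $|x|^{-2}$ over long ranges of scales. The two off-diagonal entries of the linearized system are then never large at the same scale.
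\end{remark}

\noindent\textbf{Proof of Theorem \ref{counter}.}
Let $s=-\log|x|\in[0,\infty)$, and denote $d/ds$ by a dot. For radial functions,
\[ -\Delta\phi=e^{2s}\big((N-2)\dot\phi-\ddot\phi\big).\]
Fix a smooth $\omega:\R\to[0,2]$ with $\omega=0$ on $(-\infty,2]$ and $\omega(3)=2$. The number $\eps>0$ will be small, depending only on $N$ and $\omega$.

Step 1: the slopes. Let $\vartheta:[0,\infty)\to[-3,3]$ be smooth with $|\dot\vartheta|,|\ddot\vartheta|\le\eps$. Define $\kappa$, $\alpha$ and $\beta$ by
\[ \alpha=\frac\kappa N+\Big(1-\frac\kappa N\Big)\omega(\vartheta),\qquad\beta=\frac\kappa N+\Big(1-\frac\kappa N\Big)\omega(-\vartheta),\qquad\dot\kappa=(\alpha+\beta-2)\kappa,\quad\kappa(0)=\eps .\]
Since $\omega(\vartheta)\omega(-\vartheta)=0$, we have $0<\kappa\le\eps$, $\alpha,\beta\ge\kappa/N$ and $\alpha+\beta\le2$. Also $\kappa$ is constant on any interval where $|\vartheta|=3$. Put
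\[ p=\sqrt\eps\,\exp\int_0^s\alpha,\qquad q=\sqrt\eps\,\exp\int_0^s\beta,\qquad\text{so that}\quad pq=\kappa e^{2s}.\]
The values of these functions at $s$ depend only on $\vartheta|_{[0,s]}$. We can therefore choose $\vartheta$ inductively so that $\vartheta=3(-1)^j$ on successive disjoint intervals $[s_j,s_j+T_j]$ with
\begin{equation}\label{Tj}
T_j\ge1+N\,\frac{p(s_j)+q(s_j)}{\kappa(s_j)} .
\end{equation}

Step 2: a singular solution. The equations
\[ \dot Y=(N-\beta-\kappa Y)Y-1,\qquad\dot Z=(N-\alpha-\kappa Z)Z-1 \]
have solutions on $[0,\infty)$ with values in $[1/N,2/N]$. Indeed, the right sides are negative at $1/N$ and, as $N\ge5$, positive at $2/N$. So this interval is invariant backward in $s$, and we take a limit of solutions started at $s=k\to\infty$. Define
\[ \Phi=\exp\int_0^s\kappa Y,\qquad\Psi=\exp\int_0^s\kappa Z,\qquad A=q\Phi,\qquad B=p\Psi,\]
and define $u,v$ by $u(0)=v(0)=0$ and
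\[ \dot u=e^{-2s}AY=\dot\Phi/p,\qquad\dot v=e^{-2s}BZ=\dot\Psi/q .\]
Since $\dot A/A=\beta+\kappa Y$, the equation for $Y$ says exactly that $-\Delta u=A$. Likewise $-\Delta v=B$. Moreover $u,v\le\eps^{-1/2}e^{\eps s}$.

On $[s_j,s_j+T_j]$ with $j$ odd, $\kappa$ is constant and $\alpha=\kappa/N\le\kappa Y$. So $\Phi/p$ is nondecreasing there, and $\dot u=\kappa Y\Phi/p\ge\kappa(s_j)/(Np(s_j))$. By \eqref{Tj}, $u$ increases by at least $1$ on this interval. The same holds for $v$ when $j$ is even. Thus $u$ and $v$ are diffeomorphisms of $[0,\infty)$, and we may define smooth $f$ and $g$ by
\[ f(u(s))=\Phi(s),\qquad g(v(s))=\Psi(s).\]
Then $f(0)=1$ and $f'(u)=p$, which increases from $\sqrt\eps$ to $\infty$. Also
\[ f''(u)=\frac{\alpha}{\kappa Y}\,\frac{p^2}\Phi\ge\frac{p^2}{2\Phi}.\]
The logarithmic derivative of $p^2/\Phi$ is $2\alpha-\kappa Y\ge0$, and it exceeds $1$ where $\vartheta=3$. Hence $f''>0$ and $f''\to\infty$. The same holds for $g$, with $g'(v)=q$. Finally $A=f(u)g'(v)$ and $B=f'(u)g(v)$. So $(u,v)$ solves $(H)_{1,1}$ in $\overline B_1\setminus\{0\}$.

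Step 3: a barrier. Let $\mu=(N-2)/2\ge3/2$ and
\[ \ell=\frac12\log\frac AB+\frac{\vartheta}{12}\log\eps,\qquad\zeta^1=e^{\mu s+\ell},\qquad\zeta^2=e^{\mu s-\ell}.\]
We have $2\dot\ell=\beta-\alpha+\kappa(Y-Z)+\frac16\dot\vartheta\log\eps$. Here $\dot\alpha,\dot\beta,\dot\kappa=O(\eps)$ and $\dot Y,\dot Z=O(1)$. So $|\dot\ell|\le1+C\eps|\log\eps|$ and $|\ddot\ell|\le C\eps|\log\eps|$. As $\mu^2\ge9/4$, for small $\eps$ we get
\begin{equation}\label{barrier}
-\Delta\zeta^i\ge e^{2s}\big(\mu^2-\dot\ell^2-|\ddot\ell|\big)\zeta^i\ge e^{2s}\zeta^i,\qquad\zeta^i\ge c\,e^{s/4}\qquad(i=1,2).
\end{equation}

Step 4: there is no smaller solution. Let $(\tilde u,\tilde v)$ be a classical solution of $(H)_{1,1}$ in $\overline B_1\setminus\{0\}$ with $0\le\tilde u\le u$ and $0\le\tilde v\le v$. We show that $\xi=(u-\tilde u,v-\tilde v)$ vanishes.

Fix a point $x$ and write $\tilde v(x)=v(s-\tau)$ with $0\le\tau\le s$. Let $k=\eps$ if $\vartheta(s)\ge-1$, and $k=1$ otherwise. In the first case $\vartheta\ge-2$, and hence $\beta\le\eps$, on $[s-1/\eps,s]\cap[0,\infty)$. Since always $\beta\le2$, in both cases
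\[ g'(v)-g'(\tilde v)=q(s)-q(s-\tau)\le2k\,q(s)\min\{\tau,1/\eps\}.\]
The logarithmic derivative of $e^{-2s}B$ is $-2+\alpha+\kappa Z\le\eps$. Therefore
\[ \xi^2=v(s)-v(s-\tau)\ge\frac{e^{-2s}B(s)}{eN}\min\{\tau,1/\eps\}.\]
Combining these estimates and using the convexity of $f$, we obtain
\begin{align*}
-\Delta\xi^1&=\big(f(u)-f(\tilde u)\big)g'(\tilde v)+f(u)\big(g'(v)-g'(\tilde v)\big)\\
&\le pq\,\xi^1+2eNk\,e^{2s}\frac AB\,\xi^2 .
\end{align*}
Now $pq\le\eps e^{2s}$ and $A/B=\eps^{-\vartheta/6}\zeta^1/\zeta^2$. By the definition of $k$, we have $k\eps^{-\vartheta/6}\le\eps^{1/6}$. The construction is symmetric under exchanging the two components and replacing $\vartheta$ by $-\vartheta$. So for $i=1,2$ and small $\eps$,
\begin{equation}\label{diff}
-\Delta\xi^i\le\big(\eps+2eN\eps^{1/6}\big)e^{2s}\zeta^i\max_j\frac{\xi^j}{\zeta^j}\le\frac12\,e^{2s}\zeta^i\max_j\frac{\xi^j}{\zeta^j}.
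\end{equation}

The ratios $\xi^j/\zeta^j$ vanish on $\partial B_1$. They tend to zero at the origin, by \eqref{barrier} and the bound $u,v\le\eps^{-1/2}e^{\eps s}$. If their largest value $\Lambda$ were positive, it would be attained in $B_1\setminus\{0\}$ for some index $i$. At that point $-\Delta\xi^i\ge-\Lambda\Delta\zeta^i\ge\Lambda e^{2s}\zeta^i$, which contradicts \eqref{diff}. Hence $\xi=0$.

Step 5: the extremal solution. Regard $w=(u,v)$ as a decreasing function of $r=|x|$, and let $h$ be the right side of $(H)_{1,1}$. For $0<d<1$ put $\bar w(x)=w(d+(1-d)|x|)$. This function is Lipschitz, vanishes on $\partial B_1$, and satisfies $\bar w\le w$. Since $w_r<0$ and $1/r\ge(1-d)/(d+(1-d)r)$, we have
\[ -\Delta\bar w\ge(1-d)^2h(\bar w)\]
away from the origin, and hence weakly in $B_1$. By monotone iteration, $(t,t)\in\cU$ for every $t<1$, and the minimal solutions satisfy $w_t\le w$.

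Their limit as $t\uparrow1$ is locally bounded in $\overline B_1\setminus\{0\}$, so it solves $(H)_{1,1}$ classically there. By Step 4 it equals $w$. If $(1,1)$ belonged to $\cU$, all the $w_t$ would lie below a bounded solution, which is impossible. Thus $(1,1)\in\Upsilon$, and the extremal solution is the unbounded pair $(u,v)$.
\hfill$\Box$

\end{document}
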